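# Finite-time blow-up for the two-dimensional Oldroyd-B and Hookean dumbbell systems without centre-of-mass diffusion

Claude

*Autonomous unpublished manuscript*

**Abstract.** Constantin–Kliegl and La proved that a two-dimensional dilute solution of Hookean polymers is globally regular when the polymers diffuse in space. We show that this is false without diffusion. We construct finite-energy, unforced strong solutions of the viscous Oldroyd-B system with transported polymer concentration whose stress and velocity gradient blow up at the rate $(T_*-t)^{-1}$. The initial velocity is smooth and the polymers start at equilibrium. The initial concentration lies in $W^{1,p}$ for some $p>2$, a class in which the system is locally well posed. It can be taken smooth and positive except at one point.

## 1. Introduction

We consider on $\mathbb R^2$, with $\nu>0$ and $k\ge0$,

$$
\begin{aligned}
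&\partial_tu+u\cdot\nabla u+\nabla\Pi=\nu\Delta u+\operatorname{div}\tau,\qquad \operatorname{div}u=0,\qquad \tau=\rho(B-I),\\
&\partial_tB+u\cdot\nabla B=\nabla u\,B+B\,\nabla u^T-k(B-I),\qquad \partial_t\rho+u\cdot\nabla\rho=0 .
\end{aligned}\tag{1.1}
$$

Here $(\nabla u)_{ij}=\partial_ju_i$, the polymer concentration is $\rho\ge0$, and $B$ is the positive definite conformation tensor. The Kramers stress $\sigma=\rho B$ satisfies

$$\partial_t\sigma+u\cdot\nabla\sigma=\nabla u\,\sigma+\sigma\nabla u^T-k(\sigma-\rho I).$$

Thus (1.1) is the Oldroyd-B system of [4, 12] with the diffusion removed. It is the exact closure of the Navier–Stokes–Fokker–Planck system for Hookean dumbbells.

### Known results

With diffusion, Constantin and Kliegl [4] proved global well-posedness for large data with $u_0\in H^2$ and nonnegative integrable $\sigma_0,\rho_0\in H^1$. La [12] proved the corresponding theorem for the kinetic model; see also Barrett and Süli [1].

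Without diffusion, versions of the Oldroyd-B system are locally well posed in Sobolev, $W^{1,p}$, Besov and Hölder spaces [10, 9, 2, 3]. There are global results for small data [10, 2, 5], continuation criteria [2, 13, 17], and global weak solutions for the corotational variant [16].

Large-data regularity in two dimensions is listed as open in [12] and, even for creeping flow, in the recent paper [19]. The negative results concern ill-posedness in borderline spaces [8, 15]. Thomases and Shelley [18] observed exponential growth numerically at hyperbolic points of a forced flow. To my knowledge, no finite-energy strong solution of the two-dimensional viscous system was known to blow up.

### Results

Call a scalar, vector or matrix field *symmetric* if, respectively, $\rho(Rx)=\rho(x)$, $u(Rx)=Ru(x)$ or $B(Rx)=RB(x)R$ for all $R=\operatorname{diag}(\pm1,\pm1)$. Strong solutions are defined in Section 2. They exist locally, are unique, and have $u(t)\in C^{1,\alpha}$ and $\tau(t)\in C^\alpha$ with $\alpha=1-2/p$.

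**Theorem 1.** *Let $\nu>0$ and $k\geq0$. Let $u_0$ be a symmetric divergence-free Schwartz field with $\nabla u_0(0)\neq0$. Let $\rho_0^\flat\ge0$ be smooth, symmetric and constant outside a compact set, with $\rho_0^\flat(0)=0$. The choice $\rho^\flat_0\equiv0$ is allowed.*

*For all $T,\eta>0$ there are $p>2$ and a function $\rho_0^\sharp\ge0$, smooth away from the origin and supported in $\{|x|\le\eta\}$, with*

$$\|\rho_0^\sharp\|_{L^\infty}+\|\rho_0^\sharp\|_{H^1}+\|\rho_0^\sharp\|_{W^{1,p}}<\eta,$$

*such that the strong solution of (1.1) with data $(u,\rho,B)=(u_0,\rho_0^\flat+\rho_0^\sharp,I)$ has maximal existence time $T_*\le T$. For some $C>1$ and all $t<T_*$ close to $T_*$,*

$$\frac{C^{-1}}{T_*-t}\le\|\nabla u(t)\|_{L^\infty},\ \|\tau(t)\|_{L^\infty}\le\frac C{T_*-t}.$$

*The blow-up occurs only at the origin: $|\nabla u|+|\tau|\le C(1+|x|^{-\eta})$ for all $t<T_*$.*

**Corollary 2.** *For $u_0$ as above and $T,\eta>0$, there is a concentration $\rho_0$, smooth and positive away from the origin, with $\rho_0=1$ for $|x|\geq\eta$ and $\|\rho_0-1\|_{H^1}<\eta$, whose strong solution blows up by time $T$.*

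*Proof.* Points have zero capacity in the plane. So there is a radial $\kappa\in C_c^\infty(\{|x|<\eta\};[0,1])$ with small $H^1$ norm that equals $1$ exactly at the origin. Take $\rho_0^\flat=1-\kappa$. ∎

**Corollary 3.** *The global regularity theorems of [4] and, for the Hookean potential, of [12] fail at zero diffusion, for data satisfying their hypotheses.*

*Proof.* Take $\rho_0^\flat$ compactly supported, so that $\rho_0\in L^1\cap L^\infty\cap H^1$. This covers [4]. The kinetic equation of [12], with potential $|m|^2$ and no spatial diffusion, is

$$\partial_tf+u\cdot\nabla_xf+(\nabla u\,m)\cdot\nabla_mf=\epsilon\operatorname{div}_m(\nabla_mf+2mf),\qquad \sigma=2\int m\otimes m\,f\,dm.$$

Its zeroth and second moments solve (1.1) with $k=4\epsilon$. Conversely, $f=\pi^{-1}\rho(\det B)^{-1/2}e^{-m\cdot B^{-1}m}$ solves it, with $\sigma=\rho B$. The equilibrium datum $f_0=\pi^{-1}\rho_0e^{-|m|^2}$ satisfies the moment and entropy hypotheses of [12]. Its total mass can be absorbed into the coupling constant. ∎

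**Scope.** The concentration vanishes at the blow-up point and is only Hölder continuous there, with a small exponent. The exponent $p$ tends to $2$ as $\eta\to0$, so there is no conflict with small-data theory at fixed $p$. The theorem does not decide the case of $C^\infty$ data, or of concentration bounded away from zero.

### Mechanism

Index scales by $\xi=\delta\log(1/|x|)$, with $\delta$ small. At scale $\xi$ the flow is close to $A(\xi,t)(x_1,-x_2)$. The added polymer lies in thin cusps along the compressing axis.

Once the accumulated strain reaches a threshold $\theta\xi$, the polymer at that scale has become a taut strand along the stretching axis, and it pulls the fluid outward. Each dyadic annulus then adds about $\delta e^\xi$ to the strain rate at all smaller scales. There are about $1/\delta$ annuli per unit of $\xi$, so $A\approx e^\xi$. The next unit is activated in time about $\theta e^{-\xi}$, and these times are summable.

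While a strand is turning it acts with the wrong sign. Taking $\theta$ large confines this phase to few scales. Taking $\delta$ small then controls the self-interaction of the polymer.

The reduction of a singular integral to a hyperbolic flow is in the spirit of Kiselev–Šverák [11]. The use of a small Hölder exponent is due to Elgindi [7]. Multiscale data smooth away from one point were used for the Euler equations by Córdoba, Martínez-Zoroa and Zheng [6].

## 2. Preliminaries

By rescaling $x$, $u$ and $\rho$, we assume $\nu=1$. Let $J=\operatorname{diag}(1,-1)$. Symmetry gives $\nabla u_0(0)=a_0J$, and after exchanging the axes we may assume $a_0>0$. Throughout, $\gamma=1/6$.

### 2.1. The Stokes operator

Let $\mathcal Sf(t)=\int_0^te^{(t-s)\Delta}\mathbb P\operatorname{div}f(s)\,ds$, where $\mathbb P$ is the Leray projection. We use the classical Oseen kernel bounds [14]. The kernel of $e^{t\Delta}\mathbb P\operatorname{div}$ is $O((|x|^2+t)^{-3/2})$. Its gradient $K(x,t)$ is even in $x$, has mean zero, and satisfies

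$$|\nabla^jK(x,t)|\le C(|x|^2+t)^{-2-j/2},\qquad\text{so}\qquad\int_0^\infty|\nabla^jK(x,t)|\,dt\le C|x|^{-2-j}.\tag{2.1}$$

These give the standard estimates

$$t^{-\alpha/2}\|\nabla\mathcal Sf\|_\infty+[\nabla\mathcal Sf]_\alpha\le C_\alpha[f]_\alpha,\qquad \|\mathcal Sf\|_{C^\gamma}\le C\min\{t^{1/3}\|f\|_\infty,\|f\|_{L^4}\}.\tag{2.2}$$

Here $0<\alpha<1$, the right sides are suprema over $[0,t]$, and $t\le1$ in the second estimate.

For $x\ne0$, the integral $\int_0^\infty K\,dt$ consists of second derivatives of the Stokeslet $G_{ij}=\frac1{4\pi}(-\delta_{ij}\log|x|+x_ix_j/|x|^2)$. We have $\partial_1G_{11}+\partial_2G_{12}=0$ and

$$4\pi\,\partial_1^2G_{11}=\frac{x_1^4-6x_1^2x_2^2+x_2^4}{|x|^6}.$$

Hence, for a diagonal matrix $f$ and $x=|x|(\cos\vartheta,\sin\vartheta)$,

$$\int_0^\infty(K(x,t)f)_{11}\,dt=\frac{\cos4\vartheta}{4\pi|x|^2}(f_{11}-f_{22}).\tag{2.3}$$

On the annulus $\Omega_R=\{R/2\le|x|\le2R\}$ we use the scaled norm

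$$\|f\|_R=\sup_{\Omega_R}|f|+R^\gamma[f]_{\gamma,\Omega_R}.$$

Given a reference radius $r$, put $\mu(R)=\max(R/r,r/R)$ and $\mu(z)=\mu(|z|)$.

**Lemma 4.** *Let $f$ be smooth and compactly supported, with $\|f(s)\|_R\le\mu(R)^\gamma$ for all $R>0$ and $s\le t$. Put $W=\int_0^t\int_{|z|>r}K(z,t-s)f(z,s)\,dz\,ds$. Then*

$$\|\nabla\mathcal Sf(t)-W\|_R\le C\mu(R)^\gamma\quad\text{for all }R>0.$$

*Proof.* Use radial cutoffs to write $f=f_1+f_2+f_3$, with supports in $\{|z|\le R/4\}$, $\{R/8\le|z|\le8R\}$ and $\{|z|\ge4R\}$. Note that $\mu(z)\le\mu(R)\max(|z|/R,R/|z|)$.

By (2.1), $\|\nabla\mathcal Sf_1\|_R\le CR^{-2}\int_{|z|<R}\mu(z)^\gamma dz\le C\mu(R)^\gamma$.

For $f_2$, the seminorm is bounded by (2.2). For the supremum, use

$$|K(s)*f_2|\le C\min\{s^{-1+\gamma/2}[f_2]_\gamma,\ s^{-2}\|f_2\|_{L^1}\}$$

and split the time integral at $s=R^2$.

On $\{|x|\le2R\}$ we have $R|\nabla^2\mathcal Sf_3|\le CR\int_{|z|>R}|z|^{-3}\mu(z)^\gamma dz\le C\mu(R)^\gamma$. Finally, $|\nabla\mathcal Sf_3(0,t)-W|$ is at most the integral of $C|z|^{-2}\mu(z)^\gamma$ over $\min(r,4R)\le|z|\le\max(r,8R)$. This is also at most $C\mu(R)^\gamma$. ∎

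### 2.2. Strong solutions

Let $2<p<\infty$ and $\alpha=1-2/p$. We consider data $(u_0,\rho_0,I)$ with $u_0$ Schwartz and $\rho_0-\rho_\infty\in H^1\cap W^{1,p}$ for a constant $\rho_\infty$. A *strong solution* on a compact time interval is a solution with

$$u\in C_tL^2\cap L^2_tH^1\cap L^p_tW^{2,p}\cap L_t^\infty C^{1,\alpha},\qquad \rho-\rho_\infty,\ B-I\in C_tL^2\cap L^\infty_tW^{1,p}.$$

The following facts are standard. We include the estimates because $\rho$ is variable.

**Proposition 5.**

1. *If $\rho_0-\rho_\infty\in C_c^\infty$, there is a local smooth solution. It continues as long as $\|\nabla u\|_\infty$ stays bounded.*
2. *If such a solution has $\|\nabla u\|_\infty\le V$ on $[0,t]$, its strong norms are bounded in terms of $V,t,p,k,u_0,\rho_\infty$ and $\|\rho_0-\rho_\infty\|_{H^1\cap W^{1,p}}$.*
3. *The $L^\infty_tL^2$ distance between two strong solutions is at most a constant times their initial $L^2$ distance. The constant depends on the solutions only through their strong norms.*
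4. *All data as above have a unique local strong solution.*

*Proof.* Along trajectories, $\|\rho\|_\infty$ is conserved and $\|B(t)\|_\infty\le e^{2Vt}$.

(1) Use the usual $H^s$ energy method. By the Moser inequalities, the stretching term and the transport commutator in the $B$ equation are bounded by

$$C\big(\|\nabla u\|_\infty\|B-I\|_{H^s}+(1+\|B\|_\infty)\|\nabla u\|_{H^s}\big).$$

The equation for $\rho$ is similar. Viscosity absorbs the factor $\|\nabla u\|_{H^s}$.

(2) The $L^2$ estimates bound $u$ and $B-I$ in $L^\infty_tL^2$, and $u$ in $L^2_tH^1$. Also $\|u\|_\infty\le C(\|u\|_2+V)$. The quantity $U=\|\nabla\rho\|_p+\|\nabla B\|_p$ satisfies $U'\le C(U+\|\nabla^2u\|_p)$. Maximal $L^p$ regularity gives

$$\int_0^t\|\nabla^2u\|_p^p\,ds\le C+C\int_0^tU^p\,ds.$$

Gronwall's lemma bounds both quantities. Morrey's inequality and (2.2) then bound $u$ in $C^{1,\alpha}$.

(3) Take $L^2$ estimates for the differences $\bar u,\bar\rho,\bar B$. The only delicate terms satisfy

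$$\|\bar u\cdot\nabla\rho\|_2+\|\bar u\cdot\nabla B\|_2\le U\|\bar u\|_{2p/(p-2)}\le CU\|\bar u\|_{H^1}.$$

Viscosity again absorbs $\nabla\bar u$.

(4) By (2) and (2.2), a smooth solution with $\|\nabla u\|_\infty\le V:=\|\nabla u_0\|_\infty+1$ obeys $\|\nabla u(t)\|_\infty\le V-1+Ct^{\alpha/2}$. Smooth approximations of the data therefore have a common existence time. They converge by (3), which also gives uniqueness. ∎

By uniqueness, symmetry is preserved.

## 3. The data and the main estimate

**Constants.** From now on $C,c$ are absolute constants, and $C_0$ may depend on $u_0,\rho_0^\flat,k$. The parameters are chosen in the following order.

1. We decrease $T$, depending only on $u_0,\rho^\flat_0,k$. In particular $T\le1$ and $kT\le1/2$.
2. We choose $t_1>0$, $\Lambda\geq1$, $\theta\ge8$ and then $L\geq1$, as specified in Section 7. Constants $C_*,c_*$ may depend on everything chosen so far.
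3. We take $\delta>0$ small. In particular $\theta\delta\le1$.

The notation $o(1)$ means a quantity tending to zero as $\delta\to0$, uniformly in position, scale, time and the index $N$ below. No constant depends on $N$.

Fix three smooth functions with values in $[0,1]$:

- $\beta$ is nondecreasing, equals $0$ on $(-\infty,6]$ and equals $1$ on $[7,\infty)$;
- $\chi$ is supported in $[1,5]\cup[8,\infty)$ and equals $1$ on $[2,4]\cup[9,\infty)$;
- $h$ is supported in $[2,5]$ and equals $1$ on $[3,4]$.

Put

$$r_\xi=e^{-\xi/\delta},\qquad b(\xi)=\theta\xi\beta(\xi),\qquad \chi_N(\xi)=\chi(\xi)\big(1-\beta(\xi-N+6)\big),\qquad\chi_\infty=\chi .$$

Use the coordinates $\zeta(x)=-\frac\delta2\log|x_1x_2|$ and $y(x)=\log|x_1/x_2|$. For $10\le N\le\infty$ define

$$\rho^\sharp_{0,N}(x)=\delta\Lambda\,\chi_N(\zeta)\,e^{\zeta-2b(\zeta)}\,h\big(y+2b(\zeta)\big),\tag{3.1}$$

with value $0$ on the axes. The function in Theorem 1 is $\rho_0^\sharp=\rho^\sharp_{0,\infty}$, and $p=2+\delta$. The part with $\zeta\le5$ amplifies the given strain $a_0$. The rest produces the cascade.

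On the support, away from the origin,

$$\zeta\ge1,\qquad|x_1|\asymp r_\zeta e^{-b(\zeta)},\qquad|x_2|\asymp r_\zeta e^{b(\zeta)},\qquad|x|\le r_{0.9\zeta}.\tag{3.2}$$

So $\rho^\sharp_{0,N}\in C_c^\infty(\mathbb R^2\setminus\{0\})$ for finite $N$, and $\rho^\sharp_0$ is continuous and smooth away from $0$. Since $0\le b'\le C\theta$,

$$\rho^\sharp_{0,N}+|x_1\partial_1\rho^\sharp_{0,N}|+|x_2\partial_2\rho^\sharp_{0,N}|\le C\delta\Lambda e^{\zeta-2b(\zeta)}\le C_*\delta.\tag{3.3}$$

In each quadrant $dx=\delta^{-1}r_\zeta^2\,d\zeta\,dy$. For $2\le q\le2+\delta$ this gives

$$\|\nabla\rho^\sharp_{0,N}\|_q^q\le C(\delta\Lambda)^q\delta^{-1}\int_1^\infty e^{q(\zeta-b(\zeta))+\zeta}\,d\zeta\le C_*\delta^{q-1}.$$

Hence $\rho_0^\sharp$ has the support and smallness properties in Theorem 1. The truncations are bounded in $H^1\cap W^{1,p}$ and converge to $\rho^\sharp_0$ in $L^2$.

**Proposition 6.** *Let $\delta$ be small and $10\le N<\infty$. The smooth solution with data $(u_0,\rho_0^\flat+\rho^\sharp_{0,N},I)$ exists on an interval $[0,T_N]$ with $t_1\le T_N\le T/2$. There is a function $n:[0,T_N]\to[7,N]$ such that*

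- (a) $|\nabla u|+|\tau|\le C_*\min\{e^{n(t)},\,1+|x|^{-\delta}\}$;
- (b) $\|\nabla u(t)\|_\infty$ *and* $\|\tau(t)\|_\infty$ *are at least* $c_*\delta e^{n(t)}$ *when* $n(t)\ge9$;
- (c) $c_*\min\{e^N,(T_N-t)^{-1}\}\le e^{n(t)}\le C_*(T_N-t)^{-1}$.

*Proof of Theorem 1 from Proposition 6.* Fix a small $\delta\le\eta$. Along a subsequence, $T_N\to T_*\in[t_1,T/2]$. By (a) and (c), the velocity gradients are uniformly bounded on each $[0,t]$ with $t<T_*$, for large $N$.

By Proposition 5, the solutions converge there in $L^\infty_tL^2$ to the strong solution with concentration $\rho_0^\flat+\rho_0^\sharp$. Interpolation with the uniform Hölder bounds shows that $\nabla u$ and $\tau$ converge uniformly. The bounds of the theorem now follow from (a)–(c). They show that the solution cannot be continued to $T_*$. ∎

The rest of the paper proves Proposition 6.

## 4. The bootstrap

Fix $N<\infty$. Let $\rho^\flat,\rho^\sharp$ be the transports of $\rho_0^\flat,\rho^\sharp_{0,N}$ by $u$, and put $\tau^\flat=\rho^\flat(B-I)$ and $\tau^\sharp=\rho^\sharp(B-I)$. Then

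$$u=v+w,\qquad v=e^{t\Delta}u_0+\mathcal Sg,\qquad g=\tau^\flat-u\otimes u,\qquad w=\mathcal S\tau^\sharp .$$

By symmetry and incompressibility, $\nabla v(0,t)=a(t)J$. For the same reason we can define a scalar $A$, for $\xi\ge0$, by

$$A(\xi,t)J=a(t)J+\int_0^t\!\!\int_{|z|>r_\xi}K(z,t-s)\tau^\sharp(z,s)\,dz\,ds .$$

This is the strain rate at scale $\xi$. Put

$$\varphi(\xi,t)=\int_0^tA(\xi,s)\,ds,\qquad\psi=\varphi-b(\xi),\qquad\Gamma=\partial_\xi A .$$

Let $M=2+2(1+\|u_0\|_{C^\gamma})^2$. We assume that the solution is smooth on $[0,T_1]$, where $T_1\le T$, and that for all $\xi\ge0$ and $t\le T_1$:

- **(H1)** $0\le A\le Le^\xi$, $\ \psi\le L$, $\ |\partial_\xi\varphi|\le L$, and $\int_0^te^{\xi+\psi(\xi,s)/2}ds\le L$.
- **(H2)** $\|\tau^\sharp(t)\|_{r_\xi}\le\delta^{1/2}e^{\xi+\psi(\xi,t)}$, and $\operatorname{supp}\rho^\sharp(t)\subset\{|x|\le r_{1/2}\}$.
- **(H3)** $\|g(t)\|_{C^\gamma}\le M$.
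- **(H4)** $\psi(N,t)\le0$.

We will strictly improve (H1)–(H3). Condition (H4) is the stopping rule. By (H1), $\varphi$ and $\psi$ are nondecreasing in time, and $0\le\varphi\le\theta\xi+L$.

The origin is a fixed point of the flow. So on any compact interval of smoothness, $\tau^\sharp$ vanishes near the origin and $A$ is independent of $\xi$ for large $\xi$. In particular, $\Gamma$ is bounded and the continuity argument involves only a compact range of $\xi$. All four hypotheses hold for a short time.

By (H3), (2.2) and the smallness of $T$,

$$a_0/2\le a(t)\le2a_0,\qquad\|\nabla v\|_{C^\gamma}\le C_0,\qquad\|v\|_{C^\gamma}\le\|u_0\|_{C^\gamma}+\tfrac12.\tag{4.1}$$

Now fix $\xi$ and take $r=r_\xi$ as the reference radius. Since $|\partial_\xi(\xi+\psi)|\le C_*$, hypothesis (H2) gives

$$\|\tau^\sharp(s)\|_R\le\delta^{1/2}e^{\xi+\psi(\xi,s)}\mu(R)^{C_*\delta}\qquad(R>0).$$

We have $C_*\delta\le\gamma$, and the right side is nondecreasing in $s$. Lemma 4 and (4.1) show that $E(s)=\nabla u(s)-A(\xi,s)J$ satisfies

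$$\|E(s)\|_R\le\varepsilon(s)\mu(R)^\gamma\quad(R>0),\qquad\varepsilon(s)=C\delta^{1/2}e^{\xi+\psi(\xi,s)}+C_0r^\gamma.\tag{4.2}$$

Fix $t$ as well, and put $D(s)=\varphi(\xi,t)-\varphi(\xi,s)\ge0$ for $s\le t$. For $\xi\ge1/10$, (H1) gives the key smallness estimate

$$\int_0^t\varepsilon(s)e^{D(s)/2}ds\le C\delta^{1/2}Le^{L/2}+C_0e^{-\gamma\xi/\delta+(\theta\xi+L)/2}=o(1).\tag{4.3}$$

## 5. The solution at one scale

In the next two lemmas $\xi\ge1/10$, $r=r_\xi$, and $\varphi,\psi$ are evaluated at $(\xi,t)$. Let $X(s)$ be the trajectory with $X(t)=x$, and let $Y(x)=X(0)$. Define $P(\xi,t)$ and $Q(\xi,t)$ by

$$\partial_tP=2AP-k(P-1),\qquad\partial_tQ=-2AQ-k(Q-1),\qquad P=Q=1\text{ at }t=0.\tag{5.1}$$

Explicitly, $P$ and $Q$ equal $e^{-kt\pm2\varphi}+k\int_0^te^{-k(t-s)\pm2D(s)}ds$. Therefore

$$0<Q\le1\le P\le e^{2\varphi},\qquad P-Q\ge P-1\ge\tfrac12(e^{2\varphi}-1).\tag{5.2}$$

**Lemma 7.** *On $\Omega_r$,*

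$$Y(x)=\big(x_1e^{-\varphi+e_1(x)},\,x_2e^{\varphi+e_2(x)}\big),\qquad\|e_i\|_r=o(1),\qquad|\nabla Y|\le2e^\varphi,$$

*and $\|B(t)-\operatorname{diag}(P,Q)\|_r=o(1)e^{2\varphi}$.*

*Proof.* From (4.2), for nonzero $z,z'$,

$$|E(z)|\le C\varepsilon\mu(z)^\gamma,\qquad|E(z)-E(z')|\le C\varepsilon\max\{\mu(z),\mu(z')\}^{2\gamma}\Big(\frac{|z-z'|}r\Big)^\gamma.\tag{5.3}$$

For the second bound, use the seminorm if $|z-z'|\le|z|/2$ and the supremum otherwise.

By symmetry, $u_i=0$ on $\{z_i=0\}$. Hence $u_1=(A+q_1)z_1$ and $u_2=(-A+q_2)z_2$, where

$$q_1(z)=\int_0^1E_{11}(\lambda z_1,z_2)\,d\lambda,\qquad q_2(z)=\int_0^1E_{22}(z_1,\lambda z_2)\,d\lambda.$$

Multiplying one coordinate by $\lambda$ increases $\mu$ by a factor of at most $1/\lambda$. So $q_1,q_2$ also satisfy (5.3). Integrating along the trajectory,

$$X_1(s)=x_1e^{-D(s)-\int_s^tq_1},\qquad X_2(s)=x_2e^{D(s)-\int_s^tq_2}.$$

As long as $\mu(X(s))\le4e^{D(s)}$, both integrals are $o(1)$ by (4.3). A backward continuity argument extends this to $s=0$.

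Let $F(t,s)$ be the propagator of $\dot F=\nabla u(X)F$. Since $A\ge0$, the propagator of $AJ$ from $s$ to $s'\geq s$ has norm $e^{\varphi(\xi,s')-\varphi(\xi,s)}$. Iterating Duhamel's formula gives

$$|F(t,s)-e^{D(s)J}|\le e^{D(s)}\big(e^{\int_s^t|E(X)|}-1\big)=o(1)e^{D(s)}.$$

The same holds on subintervals. Now $\nabla_xX(s)=F(t,s)^{-1}$, and a $2\times2$ matrix of determinant one has the same norm as its inverse. Thus $|\nabla_xX(s)|\le2e^{D(s)}$.

Take $x,x'\in\Omega_r$ and put $d=|x-x'|/r$. Their trajectories satisfy $|X(s)-X'(s)|\le Crd\,e^{D(s)}$. By (5.3), the values of $E$ and $q_i$ along them differ by at most

$$C\varepsilon e^{3\gamma D}d^\gamma=C\varepsilon e^{D/2}d^\gamma.$$

By (4.3), the time integral of this is $o(1)d^\gamma$. This proves $\|e_i\|_r=o(1)$. Duhamel's formula for the difference of the two propagators gives $|F(t,s)-F'(t,s)|\le o(1)e^{D(s)}d^\gamma$. The claim about $B$ now follows from

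$$B(x,t)=e^{-kt}F(t,0)F(t,0)^T+k\int_0^te^{-k(t-s)}F(t,s)F(t,s)^T\,ds.\qquad∎$$

Write $\psi_-=\max(-\psi,0)$.

**Lemma 8.** *Let $\varrho=\delta\Lambda e^{\xi-2b(\xi)+\psi_-/4}$. On $\Omega_r$ we have $0\le\rho^\sharp\le2\varrho$ and $\|\rho^\sharp\|_r\le C\varrho e^{|\psi|/2}$. If $\psi\ge-1$, then*

$$\rho^\sharp(x,t)=\delta\Lambda e^{\xi-2b(\xi)}\big(\chi_N(\xi)h(y(x)-2\psi)+o(1)\big),\tag{5.4}$$

*and $\rho^\sharp(x,t)=0$ unless $y(x)\ge2\psi+1$.*

*Proof.* We have $\rho^\sharp=\rho^\sharp_{0,N}\circ Y$. Write $y=y(x)$. The identity $|x_1x_2|=|x|^2/(2\cosh y)$ and Lemma 7 give

$$\zeta(Y)=\xi+O\big(\delta(1+|y|)\big),\qquad y(Y)+2b(\zeta(Y))=y-2\psi+o(1)(1+|y|).\tag{5.5}$$

Where $\rho^\sharp\ne0$, the second expression lies in $[2,5]$, so $|y|\le3|\psi|+6$. Since $\psi\le L$, the errors in (5.5) and in $b(\zeta(Y))$ are $o(1)(1+\psi_-)$ in this range of $y$. Outside this range both $\rho^\sharp$ and $h(y-2\psi)$ vanish. Substituting in (3.1) proves every claim except the Hölder bound.

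For that bound, let $\rho^\sharp(x,t)\ne0$ and $d=|x-x'|/r$. Then $\min_i|x_i|\ge2c\,re^{-3|\psi|}$ for an absolute $c$. If $d\ge ce^{-3|\psi|}$, the supremum bound suffices, because $3\gamma=1/2$. Otherwise,

$$\big|\log|Y_i(x)|-\log|Y_i(x')|\big|\le Ce^{3|\psi|}d+o(1)d^\gamma\le Ce^{|\psi|/2}d^\gamma\le C.$$

By (3.3), the gradient of $\rho^\sharp_{0,N}$ in logarithmic coordinates is at most $C\varrho$ on the segment joining these two points. ∎

**Improvement of (H2).** The two lemmas give

$$\|\tau^\sharp\|_{r_\xi}\le C\delta\Lambda e^{\xi+2\psi+\psi_-/4+|\psi|/2}\le C_*\delta e^{\xi+\psi}\le\tfrac12\delta^{1/2}e^{\xi+\psi}.$$

For $\xi<1/10$ the left side is zero.

If $\rho^\sharp(x,t)\ne0$ and $|x|=r_\xi$, then $\xi\geq1/2$. Lemma 7 and (3.2) give $r_\xi\le2e^{\theta\xi+L}r_{0.9}$, which forces $\xi\ge3/4$.

**Improvement of (H3).** By (H2), $|\tau^\sharp|\le\delta^{1/2}e^L|x|^{-\delta}\mathbf 1_{\{|x|\le r_{1/2}\}}$. Hence $\|\tau^\sharp\|_{L^4}=o(1)$ and $\|\tau^\sharp\|_{L^1}\le e^{-1/\delta}$. By (2.2) and (4.1), $\|u\|_{C^\gamma}\le\|u_0\|_{C^\gamma}+1$.

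For $|x|\ge r_{1/4}$ and $j=0,1,2$, the kernel bounds give $|\nabla^jw|\le Ce^{-1/\delta}|x|^{-1-j}$. So in that region $|u|\le C_0|x|$ and $\|\nabla u\|_{C^\gamma}\le C_0$. Backward trajectories from $\{|x|\ge r_{1/8}/2\}$ stay in that region. Integrating along them gives $\|B-I\|_{C^\gamma}\le C_0T$ and $\|\rho^\flat\|_{C^1}\le C_0$ on $\{|x|\ge r_{1/8}/2\}$.

For $\xi\ge1/8$ we use $\rho_0^\flat(0)=0$. Lemma 7 gives $\|\rho^\flat\|_{r_\xi}\le C_0r_\xi e^\varphi$, so

$$\|\tau^\flat\|_{r_\xi}\le C_0r_\xi e^{3(\theta\xi+L)}=o(1)r_\xi^\gamma .$$

Together these bounds give $\|\tau^\flat\|_{C^\gamma(\mathbb R^2)}\le C_0T+o(1)\le1$. Therefore $\|g\|_{C^\gamma}\le M/2$.

## 6. The strain produced by one scale

**Lemma 9.** *There are absolute constants $0<c_1\le1\le C_1$ such that, for all $\xi\ge0$,*

$$|\Gamma|\le C_1\Lambda e^\xi\min(1,e^\psi),\tag{6.1}$$

$$\Gamma\ge\Lambda e^\xi\big(c_1\chi_N(\xi)(1-e^{-2\varphi})-o(1)\big)\quad\text{wherever }\psi\ge0.\tag{6.2}$$

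*Moreover, $\Gamma=0$ for $6\le\xi\le7$.*

*Proof.* For $\xi<1/2$ both $\Gamma$ and $\chi_N$ vanish, so assume $\xi\geq1/2$. With $r=r_\xi$ and $\omega=(\cos\vartheta,\sin\vartheta)$,

$$\Gamma(\xi,t)=\frac{r^2}\delta\int_0^t\!\!\int_0^{2\pi}\big(K(r\omega,t-s)\tau^\sharp(r\omega,s)\big)_{11}\,d\vartheta\,ds.\tag{6.3}$$

For $6\le\xi\le7$ we have $|\psi|\le C_*$. By (5.5), a point with $\rho^\sharp\neq0$ would have $\zeta(Y)=\xi+o(1)$, which is outside the support of $\chi$. So $\Gamma=0$ there.

By Lemmas 7 and 8, $|\tau^\sharp|\le C\delta\Lambda e^{\xi+2\psi+\psi_-/4}$ on the circle. If $\psi\ge0$, its support lies in $\{|\cot\vartheta|\ge e^{2\psi}\}$, a set of angles of measure at most $Ce^{-2\psi}$. In all cases,

$$\int_0^{2\pi}|\tau^\sharp(r\omega,s)|\,d\vartheta\le C\delta\Lambda e^\xi\min(1,e^{\psi(\xi,s)}).$$

Since $\psi$ is nondecreasing in time, (2.1) gives (6.1).

Now suppose $\psi(\xi,t)\ge0$. We have $r^2\int_r^\infty|K(r\omega,s)|\,ds\le Cr$, so the times $s<t-r$ contribute $o(1)\Lambda e^\xi$ to (6.3).

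For the remaining times, $D(s)\le Le^\xi r=o(1)$. By (5.1), $P$ and $Q$ vary by $o(1)e^{2\varphi}$ over these times. Lemma 7, (5.4) and $\psi\le L$ give

$$\tau^\sharp(r\omega,s)=\delta\Lambda e^\xi\Big(\chi_N(\xi)e^{-2b(\xi)}h(y-2\psi)\operatorname{diag}(P-1,Q-1)+o(1)\Big).\tag{6.4}$$

Here $y=\log|\cot\vartheta|$, and $\psi,P,Q$ are evaluated at time $t$. If $t\ge r$, then (2.3) yields

$$\Gamma=\Lambda e^\xi\Big(\chi_N(\xi)\,\frac{e^{-2b(\xi)}(P-Q)}{4\pi}\int_0^{2\pi}h(y-2\psi)\cos4\vartheta\,d\vartheta+o(1)\Big).$$

If $t<r$, the formula still holds. In that case $P-1$ and $Q-1$ are $o(1)$, so both sides are $o(1)\Lambda e^\xi$.

On the support of the integrand $|\tan\vartheta|\le e^{-2}$, so $\cos4\vartheta\ge1/2$. The set of angles where $h(y-2\psi)=1$ has measure at least $ce^{-2\psi}$. Finally, (5.2) gives $e^{-2b-2\psi}(P-Q)\ge\frac12(1-e^{-2\varphi})$. This proves (6.2). ∎

## 7. The front

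It is essential that $c_1$ and $C_1$ are absolute. Put

$$C_2=(C_1+2)e^7,\qquad c_2=\frac{c_1e^{-9}}4,\qquad t_1=\frac T{2(1+18C_2/c_2)},\qquad\theta=C_2\Lambda t_1 .$$

Choose $\Lambda\ge\max(1,a_0)$ so large that

$$\theta\ge4C_1\Big(1+\frac4{c_2}\Big),\qquad\Lambda e^{7-6\theta}\le\frac{a_0}{12},\qquad c_1\Lambda\big(1-e^{-a_0t_1/3}\big)\frac{t_1}2\ge1.\tag{7.1}$$

We now improve (H1). All times below lie in $[0,T_1]$. By (4.1) and (6.1),

$$A\le(C_1+2)\Lambda e^\xi,\qquad\text{and hence}\qquad\psi(7,t)\le-6\theta\quad\text{for }t\le t_1.\tag{7.2}$$

**Step 1: the outer scales amplify the initial strain.** On $[0,6]$ we have $\psi=\varphi\ge0$, so (6.2) applies. On $[6,7]$, $\Gamma=0$. Thus $A\ge a_0/2-o(1)\ge a_0/3$ for $\xi\le7$.

For $t\ge t_1/2$, the interval $[2,3]$ in (6.2) then gives $A\ge c_1\Lambda(1-e^{-a_0t_1/3})$ on $[3,7]$. By (7.1), $\varphi\ge1$ on $[3,7]$ for $t\geq t_1$. Using the interval $[3,4]$ in (6.2), we obtain

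$$A(7,t)\ge c_1\Lambda\qquad(t\ge t_1).\tag{7.3}$$

**Step 2: there is a single front.** Let

$$Z(t)=\sup\{|\partial_\xi\varphi(\xi,s)|:\ \xi\ge7,\ s\le t,\ \psi(\xi,s)\le0\}.$$

Then $Z(0)=0$. Since $\psi$ is nondecreasing in time, $0\le Z(t')-Z(t)\le(t'-t)\sup|\Gamma|$ for $t'>t$. So $Z$ is continuous. We show that $Z(t)\le\theta/2$ implies $Z(t)\le\theta/4$.

Assume $Z(t)\le\theta/2$ and let $s\le t$. At every $\xi\geq7$ where $\psi\le0$,

$$-3\theta/2\le\partial_\xi\psi\le-\theta/2.\tag{7.4}$$

Consequently $\{\xi\ge7:\psi(\xi,s)\le0\}$ is a half-line $[n(s),\infty)$. The function $n$ is nondecreasing, and $n\le N$ by (H4). We have $\psi(n,s)=0$ if $n>7$, and $\psi(n,s)\geq-7\theta$ in all cases. By (6.1), (7.4) and (7.1),

$$\int_n^\infty|\Gamma|\,d\xi\le\frac{C_1\Lambda e^{n+\psi(n,s)}}{\theta/2-1}\le c_2\Lambda e^{n+\psi(n,s)}.\tag{7.5}$$

*Times $s\le t_1$.* By (7.2), $n=7$. Step 1, (7.5) and (7.1) give $A\ge a_0/4$ at every scale. For $\xi\ge7$ we also have $\xi+\psi/2\le7-3\theta$. These times therefore contribute at most $\Lambda t_1e^{7-3\theta}\le1$ to $\Lambda\int e^{\xi+\psi/2}ds$.

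*Times $s\ge t_1$.* On $[7,n)$ we have $\psi>0$, hence $\varphi\ge1$. For $7\le\xi\le n$, (7.3) and (6.2) give

$$A(\xi,s)\ge c_1\Lambda+\tfrac12c_1\Lambda(e^\xi-e^9)_+-o(1)\Lambda e^\xi\ge2c_2\Lambda e^\xi .$$

Together with (7.5), this yields

$$A(\xi,s)\ge c_2\Lambda e^{\min(\xi,n(s))}\qquad(\xi\ge7,\ s\ge t_1).\tag{7.6}$$

For $\xi\ge n$, (7.4) gives $n\ge\xi+2\psi/\theta\ge\xi+\psi/4$. Therefore $\partial_s\psi=A\ge c_2\Lambda e^{\xi+\psi/4}$.

Combining the two time ranges, whenever $\xi\geq7$, $s\le t$ and $\psi(\xi,s)\le0$,

$$\Lambda\int_0^se^{\xi+\psi/2}ds'\le1+\frac1{c_2}\int_{-\infty}^0e^{\psi/4}d\psi=1+\frac4{c_2}.\tag{7.7}$$

By (6.1) and (7.1), $|\partial_\xi\varphi(\xi,s)|\le C_1(1+4/c_2)\le\theta/4$. This closes the argument for $Z$. Hence (7.4)–(7.7) hold on all of $[0,T_1]$.

**Step 3: the front accelerates.** Let $s\ge t_1$ and $n=n(s)$. By (7.4), $\psi(n+1,s)>-9\theta$. By (7.6), $A(n+1,\cdot)\ge c_2\Lambda e^n$ from time $s$ on. So the front passes $n+1$ within time $9\theta e^{-n}/(c_2\Lambda)$, unless $T_1$ comes first.

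The front cannot pass $N$. Iterating and summing the geometric series gives

$$T_1-s\le\frac{18\theta}{c_2\Lambda}e^{-n(s)}\qquad(t_1\le s\le T_1).\tag{7.8}$$

In particular $T_1\le t_1+18\theta/(c_2\Lambda)=T/2$.

**Step 4: no scale is stretched far past its threshold.** Suppose $\xi\ge7$ and $\psi(\xi,t)>0$. There is a time $s\in[t_1,t)$ with $\psi(\xi,s)=0$, and then $n(s)=\xi$. By (7.8) and (7.2),

$$t-s\le\frac{18\theta}{c_2\Lambda}e^{-\xi},\qquad\psi(\xi,t)\le\frac{18(C_1+2)\theta}{c_2}.$$

For $\xi\le7$ we simply have $\psi\le C_2\Lambda T$.

These bounds and (7.7) control $\int_0^te^{\xi+\psi/2}ds$ for every $\xi$. By (6.1), $|\partial_\xi\varphi|$ is at most $C_1\Lambda$ times this integral. All these bounds, and the bound for $e^{-\xi}A$ in (7.2), depend only on $\Lambda,\theta,T$. We define $L$ to be twice the largest of them. We have also shown that $A\ge\min(a_0/4,c_2\Lambda)>0$. Thus (H1) is strictly improved.

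### Proof of Proposition 6

By (H1), (7.2), (7.4) and (7.5),

$$A+e^{\xi+\psi}\le C_*e^{\min(\xi,n(t))}.$$

Since $e^\xi=|x|^{-\delta}$ on $|x|=r_\xi$, (4.2) with $R=r_\xi$ and (H2) give the bound (a) for $\nabla u$ and $\tau^\sharp$ in the unit ball. The stress $\tau^\flat$, and $\nabla u$ outside the unit ball, were bounded in Section 5. This proves (a).

In particular $\|\nabla u\|_\infty\le C_*e^N$, so the smooth solution continues by Proposition 5. Since (H1)–(H3) improve and $T_1\le T/2$, the bootstrap can end only at a time $T_N$ with $\psi(N,T_N)=0$. Then $n(T_N)=N$ and $t_1\le T_N\le T/2$.

For (b), take $\xi=n(t)\ge9$. Then $\psi=0$, $\varphi\geq1$ and $\chi_N(\xi)=1$. By (7.6) and (4.2), $|\nabla u|\ge\frac12c_2\Lambda e^n$ on $|x|=r_\xi$. At a point of this circle with $y=7/2$, (6.4) and (5.2) give $\tau^\sharp_{11}\ge\frac14\delta\Lambda e^n$. There $B_{11}>1$, so $\tau_{11}\ge\tau^\sharp_{11}$.

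The upper bound in (c) is (7.8) for $t\ge t_1$, and it follows from $n=7$ for $t\le t_1$. The lower bound is clear if $n=n(t)>N-1$. Otherwise,

$$\psi(n+1,t)\le-\theta/2,\qquad\psi(n+1,T_N)\ge0,\qquad\partial_t\psi(n+1,\cdot)\le Le^{n+1}.$$

Hence $T_N-t\ge c_*e^{-n}$. This proves Proposition 6, and with it Theorem 1. ∎
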